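\documentclass{article}
\usepackage[english]{babel}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage[letterpaper, portrait, margin=1.2in]{geometry}
\usepackage{thmtools,thm-restate}
\usepackage{hyperref}

\declaretheorem[name=Theorem, numberwithin=section]{theorem}
\declaretheorem[name=Lemma, sibling=theorem]{lemma}
\declaretheorem[name=Claim, sibling=theorem]{claim}
\declaretheorem[name=Fact, sibling=theorem]{fact}
\declaretheorem[name=Remark, numbered=no]{remark}

\newcommand{\Cov}{\textup{Cov}}
\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\LP}{\mathrm{LP}}

\title{A $4$-Approximation Algorithm for Generalized Min Sum Set Cover}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
In the \emph{generalized min-sum set cover} (GMSSC) problem, every hyperedge $e$ of a hypergraph has a requirement $k_e$. An ordering of the vertices covers $e$ at the position of the $k_e$-th vertex of $e$, and the sum of these positions is to be minimized.

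We give a deterministic polynomial-time $4$-approximation algorithm for GMSSC. The best previous guarantee was $4.509$, due to Bhangale and Zhang~\cite{BhangaleZ26}. The factor $4$ is optimal unless P$=$NP, even when all requirements equal one. The algorithm modifies the kernel $\alpha$-point rounding of Bansal, Batra, Farhadi, and Tetali~\cite{BansalBFT21} in two ways. It measures time by the logarithm of the weight that the linear program leaves uncovered, and it gives each vertex a deadline that looks ahead in the fractional solution. The analysis rests on a sharp bound on the expected time at which a single hyperedge is covered.
\end{abstract}

\section{Introduction}

This paper shows that the following two ordering problems have the same approximation threshold.

\subparagraph*{Min Sum Set Cover Problem:} An instance of min sum set cover (MSSC) is a hypergraph $(V,E)$. In an ordering of $V$, the cover time of an edge is the position of its first vertex, and the cost of the ordering is the sum of the cover times. Feige, Lov\'asz, and Tetali~\cite{FeigeLT04} proved that the greedy algorithm is a $4$-approximation, and that a $(4-\epsilon)$-approximation is NP-hard for every $\epsilon>0$.

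\subparagraph*{Generalized Min Sum Set Cover Problem:} In generalized min sum set cover (GMSSC), each edge also has an integer requirement $1\le k_e\le |e|$, and its cover time is the position of its $k_e$-th vertex. Azar, Gamzu, and Yin~\cite{AzarGY09} introduced the problem under the name multiple intents re-ranking and gave a logarithmic approximation. Bansal, Gupta, and Krishnaswamy~\cite{BansalGK10} obtained the first constant factor, $485$, from a linear program (LP) with the Knapsack Cover (KC) inequalities of~\cite{CarrFLP00}. The factor was lowered to $28$ by Skutella and Williamson~\cite{SkutellaW11} using $\alpha$-points, to $12.4$ by Im, Sviridenko, and van der Zwaan~\cite{ImSZ14} using a configuration LP, and to $4.642$ by Bansal, Batra, Farhadi, and Tetali~\cite{BansalBFT21} using kernels. Most recently, Bhangale and Zhang~\cite{BhangaleZ26} sharpened the analysis of the last algorithm to $4.509$. Factors of at most $4$ were known in special cases, including $k_e=|e|$ (min latency set cover, see~\cite{HassinL05,HallSSW97}) and $k_e=\max\{1,|e|-1\}$~\cite{HappachS}.

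\subsection{Our Results}

Our main theorem closes the gap between $4$ and $4.509$. We allow each edge to have a positive rational weight $w_e$, which multiplies its cover time.

\begin{restatable}{theorem}{main}
\label{thm:main}
There is a deterministic polynomial-time $4$-approximation algorithm for the generalized min sum set cover problem.
\end{restatable}

By the hardness result of~\cite{FeigeLT04}, no smaller constant is possible unless P$=$NP. The authors of~\cite{BansalBFT21} had identified $4.509$ as the limit of their approach, and~\cite{BhangaleZ26} asked whether that framework can reach the optimal ratio. We keep its independent $\alpha$-point rounding, but we change the relaxation, the kernel, and the way costs are charged.

\subsection{Techniques}

In~\cite{BansalBFT21}, fractional mass placed at time $t'$ is sampled at every later time $t$ at rate $\beta/t$. Equivalently, it is sampled at unit rate with respect to the clock $\beta\ln t$. Each edge is then compared with its own LP cost.

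Our first change is the clock. Let $W$ be the total weight, and let $U(t)$ be the weight that the LP leaves uncovered at time $t$. We use the clock $2\ln(W/U(t))$, which runs at the rate $2/t$ used for MSSC in~\cite{BansalBFT21} wherever $U(t)$ is proportional to $1/t$. We also charge vertices instead of edges: a vertex pays the weight of the edges that are uncovered when it is scheduled. A unit of mass released at clock time $\theta$ pays $W\ee^{-\theta/2}$ in the LP, so we may charge it $4W\ee^{-\theta/2}$.

This budget is tight. Suppose that every edge is covered an exponential time of mean one after the LP covers it. Then the uncovered weight at clock time $s$ is about $2W\ee^{-s/2}$, and sampling from time $\theta$ on uses the whole budget. We therefore need the following statement without any loss: \emph{in expectation, every edge is covered at most one clock unit after the LP covers it.}

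Plain $\alpha$-point rounding does not have this property. Suppose an edge needs $k-1$ particular vertices and one out of many others, and all of this mass is released at time $0$. For large $k$, the expected delay is close to $1+1/\ee$. Our second change is to give each vertex a deadline at which it is scheduled with certainty. The deadline depends on how much of the vertex has been sampled and on how much of it will be released in the next two clock units. Looking ahead is in the spirit of ordering jobs by their LP completion times~\cite{HallSSW97}.

The deadlines must be early enough to give the statement above, and late enough to fit in the budget. We prove the first property by a backward induction over the deadlines of an edge. When a vertex reaches its deadline, the part of the edge that it does not supply is a surplus for the other vertices. A surplus of this kind was first exploited in~\cite{BhangaleZ26}. The induction step reduces to an inequality for sums of Bernoulli random variables. For the second property, we bound the uncovered weight over any window of time, using the first property and a tail bound from~\cite{BansalBFT21}.

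\subsection{Organization}

Section~\ref{section:GMSSC} gives the linear program and the rounding algorithm, and derives Theorem~\ref{thm:main} from a bound on the uncovered weight. Section~\ref{section:edge} bounds the expected cover time of a single edge. Section~\ref{section:weight} uses this to prove the bound on the uncovered weight. Section~\ref{section:bernoulli} proves the inequality for Bernoulli sums that is needed in Section~\ref{section:edge}.

\section{Generalized Min Sum Set Cover}
\label{section:GMSSC}

We write $n=|V|$, $W=\sum_e w_e$, and $c_+=\max\{c,0\}$. The upright $\ee$ is the base of the natural logarithm.

\subsection{Linear Program}

The time slots are $t=1,\dots,n$. The variable $x_{v,t}$ indicates that vertex $v$ occupies slot $t$, and $y_{e,t}$ indicates that the cover time of $e$ is $t$. For $v\in e$, the variable $x_{e,v,t}$ indicates that the cover time of $e$ is $t$ and that $v$ is among the first $k_e$ vertices of $e$. All variables are non-negative.
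\begin{alignat}{2}
\textrm{Minimize}\quad&\sum_e w_e\sum_t t\,y_{e,t}\quad\text{s.t.}\notag\\
&\sum_v x_{v,t}\le 1,\qquad \sum_t x_{v,t}\le 1,\qquad \sum_t y_{e,t}=1,\quad&&\forall e,v,t,\label{lp:pack}\\
&x_{e,v,t}\le y_{e,t},\qquad \sum_{v\in e}x_{e,v,t}=k_e\,y_{e,t},&&\forall e,t,\ v\in e,\label{lp:cover}\\
&\sum_{t'\le t}x_{e,v,t'}\le\sum_{t'\le t}x_{v,t'},&&\forall e,t,\ v\in e.\label{lp:link}
\end{alignat}
Every ordering gives a feasible solution of the same cost. Hence the optimal value, denoted $\LP$, is a lower bound on the optimum. Also $\LP\le nW$. The program has polynomial size, implies the KC inequalities, and is a compact relative of the configuration LP of~\cite{ImSZ14}.

\subsection{Rounding algorithm}

Fix an optimal solution, and spread each variable of slot $t$ uniformly over $(t-1,t]$. This turns $x_v$, $y_e$, and $x_{e,v}$ into measures on $(0,n]$. For real $t\in[0,n]$, define
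\[
U(t)=\sum_e w_e\,y_e\big((t,n]\big)\qquad\text{and}\qquad C(t)=2\ln\frac{W}{U(t)}.
\]
The function $U$ is continuous and non-increasing, and $\int_0^nU(t)\,dt=\LP-W/2$. Mass located at $t$ is \emph{released} at clock time $C(t)$. Mass located where $U(t)=0$ is discarded; this includes no mass of any $y_e$. Let $\mu_v$, $\lambda_e$, and $\mu_{e,v}$ be the images of $x_v$, $y_e$, and $x_{e,v}$ under $C$. These are measures on $[0,\infty)$. The definition of $C$ and the constraints (\ref{lp:pack})--(\ref{lp:link}) give, for all $s\ge0$,
\begin{gather}
\sum_e w_e\,\lambda_e\big((s,\infty)\big)=W\ee^{-s/2},\label{eq:clock}\\
W\sum_v\int \ee^{-\theta/2}\,d\mu_v(\theta)\le\int_0^nU(t)\,dt=\LP-\frac W2,\label{eq:volume}\\
\mu_{e,v}\le\lambda_e,\qquad \sum_{v\in e}\mu_{e,v}=k_e\lambda_e,\qquad \mu_{e,v}([0,s])\le\mu_v([0,s]).\label{eq:config}
\end{gather}
From now on, time means clock time.

Let $\mu$ be a measure on $[0,\infty)$ of total mass at most one. For $s\ge0$, put $x_\mu(s)=\mu([0,s])$ and
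\begin{align*}
z_\mu(s)&=\int_0^s x_\mu(t)\,dt=\int(s-\theta)_+\,d\mu(\theta),\\
a_\mu(s)&=\frac12\int_s^{s+2}x_\mu(t)\,dt=\int\Big(1-\frac{(\theta-s)_+}{2}\Big)_+d\mu(\theta).
\end{align*}
Thus $z_\mu$ is the amount sampled so far, and $a_\mu\le1$ is the look-ahead. Define
\[
\rho(p)=1-\frac{\bar p}{2}-\frac{\bar p^{\,2}}{8},\qquad\text{where }\bar p=\min\{p,4/5\}.
\]
Note that $0.52\le\rho\le1$ and $-0.7\le\rho'\le0$. For $\alpha\in[0,1]$, the \emph{deadline} and the \emph{tentative time} are
\begin{align*}
d_\mu&=\min\big\{s\ge0:\ z_\mu(s)+\rho(z_\mu(s))\,a_\mu(s)\ge1\big\},\\
\tau_\mu(\alpha)&=\min\big\{s\ge0:\ z_\mu(s)\ge\alpha\ \text{ or }\ s\ge d_\mu\big\},
\end{align*}
with $\min\emptyset=\infty$. The deadline is finite unless $\mu=0$. We replace the subscript $\mu_v$ by $v$.

\begin{algorithm}[ht]
\caption{$\alpha$-point rounding with deadlines}
\label{alg:round}
\begin{algorithmic}
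\State Solve the linear program, and compute the clock $C$ and the measures $\mu_v$.
\For{$v\in V$}
\State Draw $\alpha_v$ uniformly from $[0,1]$, independently of the other vertices.
\State $\tau_v\gets\tau_{\mu_v}(\alpha_v)$.
\EndFor
\State \Return the ordering by increasing $\tau_v$, breaking ties by vertex index.
\end{algorithmic}
\end{algorithm}

\begin{fact}
\label{fact:basic}
Let $\mu$ and $\mu'$ be as above.
\begin{enumerate}
\item If $\mu\ne0$ and $p=z_\mu(d_\mu)$, then $p\le 1$ and $a_\mu(d_\mu)=(1-p)/\rho(p)$. For uniform $\alpha$, the time $\tau_\mu(\alpha)$ has density $x_\mu$ on $[0,d_\mu)$ and an atom of mass $1-p$ at $d_\mu$.
\item If $x_{\mu'}\le x_\mu$ everywhere, then $\tau_{\mu'}(\alpha)\ge\tau_\mu(\alpha)$ for all $\alpha$.
\end{enumerate}
\end{fact}
\begin{proof}
The function $z_\mu+\rho(z_\mu)a_\mu$ is continuous and is at most $1$ at time $0$, so it equals $1$ at the deadline. This gives the first item. For the second, $p+\rho(p)a$ is increasing in both $p$ and $a$ when $a\le1$.
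\end{proof}

\subsection{Analysis}

Let $T_e$ be the $k_e$-th smallest of the times $\tau_v$, $v\in e$. It is finite with probability one, since at least $k_e$ vertices of $e$ have $\mu_v\neq0$. For real $s$, define the expected uncovered weight
\[
R(s)=\sum_e w_e\Pr[T_e\ge s],
\]
and put $R(\infty)=0$. Consider the four pairs
\[
\mathcal L=\{(1,\,0.39),\ (0.865,\,0.2),\ (0.73,\,0.1),\ (0.52,\,0)\}.
\]
The following lemma is proved in Section~\ref{section:weight}.

\begin{restatable}{lemma}{window}
\label{lemma:window}
For every real $d$, every $u\ge0$, and every $(\kappa,\nu)\in\mathcal L$,
\[
\int_{d-u}^dR(s)\,ds+(\kappa-\nu u)\,R(d)\le4W\ee^{-(d-u)/2}.
\]
\end{restatable}

The lemma says that a unit of mass can pay for being sampled for time $u$, and can then pay for an additional probability $\kappa-\nu u$. The next claim shows that this suffices for the atom at the deadline.

\begin{claim}
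\label{claim:lines}
For every $p\in[0,1]$, some $(\kappa,\nu)\in\mathcal L$ satisfies $\rho(p)(1-p+\nu p)\le\kappa(1-p)$.
\end{claim}
\begin{proof}
The last pair works for $p\ge0.8$. On $[0,0.8]$ the left side is convex, as its second derivative is at least $-\frac14+(1-\nu)>0$. It therefore suffices to check the endpoints of the following intervals. The left sides are rounded up.
\[
\begin{array}{c|c|c|c}
(\kappa,\nu)&\text{interval}&\text{left endpoint}&\text{right endpoint}\\\hline
(1,\,0.39)&[0,\,0.5]&1\le1&0.4996\le0.5\\
(0.865,\,0.2)&[0.5,\,0.7]&0.4313\le0.4325&0.2591\le0.2595\\
(0.73,\,0.1)&[0.7,\,0.8]&0.2179\le0.219&0.1456\le0.146
\end{array}
\]
\end{proof}

We now bound the payment of one vertex. The parameter $\eta$ is only used to absorb numerical errors.

\begin{lemma}
\label{lemma:vertex}
For every vertex $v$ and every $\eta\ge0$,
\[
\E[R(\tau_v-\eta)]\le4W\ee^{\eta/2}\int\ee^{-\theta/2}\,d\mu_v(\theta).
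\]
\end{lemma}
\begin{proof}
Assume $\mu_v\ne0$, as otherwise both sides vanish. The function $\tilde R(s)=R(s-\eta)$ satisfies Lemma~\ref{lemma:window} with $W$ replaced by $W\ee^{\eta/2}$. Let $d=d_v$ and $p=z_v(d)$, and take $(\kappa,\nu)$ from Claim~\ref{claim:lines}. By Fact~\ref{fact:basic}, $1-p\le\kappa\,a_v(d)-\nu z_v(d)$. Hence
\begin{align*}
\E[\tilde R(\tau_v)]&=\int_0^dx_v(s)\tilde R(s)\,ds+(1-p)\tilde R(d)\\
&\le\int_{[0,d]}\Big(\int_\theta^d\tilde R(s)\,ds+\big(\kappa-\nu(d-\theta)\big)\tilde R(d)\Big)d\mu_v(\theta)\\
&\qquad+\int_{(d,\infty)}\Big(1-\frac{\theta-d}2\Big)_+\kappa\tilde R(d)\,d\mu_v(\theta).
\end{align*}
Both integrands are at most $4W\ee^{\eta/2}\ee^{-\theta/2}$. For the first, use Lemma~\ref{lemma:window} with $u=d-\theta$. For the second, use it with $u=0$, together with $(1-t)_+\le\ee^{-t}$.
\end{proof}

The vertices of $e$ are correlated with $T_e$. The next lemma shows that ignoring this costs at most one slot. Let $\tau'_v$, $v\in V$, be independent copies of the tentative times.

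\begin{lemma}
\label{lemma:self}
For every edge $e$, we have $k_e\le1+\sum_{v\in e}\Pr[\tau_v'\le T_e]$.
\end{lemma}
\begin{proof}
Assume $k_e\ge2$. Let $T_{e,v}$ be the $(k_e-1)$-th smallest tentative time in $e\setminus\{v\}$. It is at most $T_e$ and is independent of $\tau_v$. Thus $\Pr[\tau'_v\le T_e]\ge\Pr[\tau_v\le T_{e,v}]$. The event $\tau_v\le T_{e,v}$ holds whenever $v$ is among the first $k_e-1$ vertices of $e$. So these probabilities sum to at least $k_e-1$.
\end{proof}

\main*

\begin{proof}
We analyze a finite-precision version of Algorithm~\ref{alg:round} and then derandomize it. Let $N=2n$ and $\eta=1/(8n)$. Round $\alpha_v$ down to a multiple of $1/N$, and let $\tau_v^-$ be the resulting tentative time. Then $\tau_v^-\le\tau_v$, and $\Pr[\tau_v^-\le s]\le\Pr[\tau_v\le s]+1/N$ for every $s$. Give $v$ a key that approximates $\tau_v^-$ within $\eta/2$, and let $\sigma$ be the ordering by keys, with ties broken by index.

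Write $\Cov_\sigma(e)$ for the cover time of $e$ in $\sigma$. If $v\notin e$ appears before $e$ is covered, then $\tau_v^-\le T_e+\eta$. Since $T_e$ is independent of $\alpha_v$ for $v\notin e$, Lemma~\ref{lemma:self} gives
\[
\E[\Cov_\sigma(e)]\le k_e+\sum_{v\notin e}\Pr[\tau_v'\le T_e+\eta]+\frac nN\le\frac32+\sum_{v\in V}\Pr[\tau_v'\le T_e+\eta].
\]
Multiply by $w_e$ and sum over the edges. By Lemma~\ref{lemma:vertex} and (\ref{eq:volume}),
\[
\sum_ew_e\E[\Cov_\sigma(e)]\le\frac32W+\sum_v\E[R(\tau_v-\eta)]\le\frac32W+4(1+\eta)\Big(\LP-\frac W2\Big)\le4\,\LP,
\]
where the last step uses $4\eta\,\LP\le W/2$.

The $N$ possible keys of each vertex can be computed in polynomial time. Since $U$ is linear on each slot, $x_v(s)$ consists of $O(n)$ pieces of the form $c_1-c_2\ee^{-s/2}$ with rational $c_1,c_2$. Hence $z_v$ and $a_v$ can be evaluated to any precision, and a finite deadline is at most exponential in the input size. Moreover, both $F=z_v$ and $F=z_v+\rho(z_v)a_v$ satisfy $F'(s)\ge F(s)/(4s+4)$ almost everywhere. For the first this follows from convexity. For the second, $F'(s)\ge x_v(s+2)/4$ and $F(s)\le(s+1)x_v(s+2)$. So binary search with polynomially many bits locates the times at which these functions reach the levels $1/N,2/N,\dots,1$.

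Finally, the keys are independent, and each has $N$ equally likely outcomes. The cover time of $e$ is $k_e$ plus the number of vertices $v\notin e$ that are preceded by fewer than $k_e$ vertices of $e$. Given the key of $v$ and any set of other keys, the probability of this event is a tail of a sum of independent Bernoulli variables, which dynamic programming computes exactly. The method of conditional expectations therefore finds an ordering of cost at most $4\,\LP$.
\end{proof}

\begin{remark}
The guarantee holds for the total cost, and we do not claim it for each edge separately. The proof also uses (\ref{lp:cover}) and (\ref{lp:link}), so it does not determine the integrality gap of the KC relaxation of~\cite{BansalGK10}.
\end{remark}

\section{The Cover Time of a Single Edge}
\label{section:edge}

A \emph{fractional edge} consists of an integer $k\ge1$, a random variable $\theta\ge0$ with law $\lambda$ and finite mean, and finitely many measures $\mu_v$ such that
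\[
\mu_v\le\lambda\quad\text{for all }v,\qquad\text{and}\qquad\sum_v\mu_v\ge k\lambda.
\]
Its \emph{cover time} $T$ is the $k$-th smallest of the times $\tau_v=\tau_{\mu_v}(\alpha_v)$, where the $\alpha_v$ are independent and uniform. In this section, and in Lemma~\ref{lemma:truncate}, the subscript $v$ refers to these measures.

\begin{restatable}{theorem}{mean}
\label{thm:mean}
Every fractional edge satisfies $\E[T]\le\E[\theta]+1$.
\end{restatable}

The constant is sharp. If $k=1$, $\theta=0$, and $\lambda$ is split evenly among many vertices, then $T$ is nearly exponential with mean one.

Fix a fractional edge, and let $\bar\mu_v=\lambda-\mu_v$. Define
\[
y(s)=\Pr[\theta\le s],\qquad z(s)=\E[(s-\theta)_+],\qquad\ell(s)=\E[(\theta-s)_+],\qquad I(s)=\int_s^\infty\Pr[T>t]\,dt.
\]
Then $z'=y$ and $\ell'=y-1$ almost everywhere, and $s=\E[\theta]+z(s)-\ell(s)$.

Number the vertices so that $d_1\le d_2\le\cdots$, and put $d_0=0$. At least $k$ of the measures are nonzero, so $T\le d_k<\infty$. A \emph{state} is a pair $(s,i)$ with $0\le i<k$ and $d_i\le s\le d_{i+1}$. In this state we regard the first $i$ vertices as scheduled, so the remaining requirement is $r=k-i$. Let $S=\sum_{v>i}Y_v$, where the $Y_v$ are independent Bernoulli variables with means $z_v(s)$, and put
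\begin{equation}
\label{eq:fpiD}
f=\Pr[S<r],\qquad\pi=\Pr[S=r],\qquad D=\E[(r-S)_+].
\end{equation}
If $s<d_{i+1}$, then $f=\Pr[T>s]$. The definition of a fractional edge gives
\begin{equation}
\label{eq:surplus}
\sum_{v>i}\mu_v\ge r\lambda+\sum_{v\le i}\bar\mu_v,\qquad\text{and in particular}\qquad\E[S]\ge rz(s).
\end{equation}

We use two facts about Bernoulli sums. The first is due to Bansal, Batra, Farhadi, and Tetali.

\begin{theorem}[{\cite[Theorem 5 of the arXiv version]{BansalBFT21}}]
\label{thm:tail}
Let $S$ be a sum of independent Bernoulli random variables, let $r$ be a positive integer, and suppose that $\gamma=\E[S]/r\ge1$. Then
\[
\Pr[S<r]\le P(\gamma):=\ee^{-\gamma}(\ee/2)^{\exp(1-\gamma)}.
\]
\end{theorem}

The function $P$ is decreasing and convex on $[1,\infty)$, and $P(1)=1/2$. With (\ref{eq:surplus}), we obtain
\begin{equation}
\label{eq:tail}
\Pr[T>s]\le P(z(s))\le\tfrac12\ee^{1-z(s)}\qquad\text{whenever }z(s)\ge1.
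\end{equation}
The second fact is proved in Section~\ref{section:bernoulli}.

\begin{restatable}{theorem}{bern}
\label{thm:bernoulli}
Let $r$ be a positive integer, let $z,\ell\ge0$, and let $S$ be a sum of independent Bernoulli random variables with $\E[S]\ge rz$. Define $f,\pi,D$ by (\ref{eq:fpiD}), and let $L=(r+1)\ell$. Suppose that either
\begin{enumerate}
\item[(i)] $z\le1$ and $D>r(1-z)+r\ell(1-f)$, or
\item[(ii)] $z>1$ and $\ell\le1$.
\end{enumerate}
Then $\ell\le1$, and for every $0\le p\le\min\{z,1\}$,
\[
D+Lf\le\big((r+1)\rho(p)-1+p\big)\big(f+(1+L)\pi\big).
\]
\end{restatable}

For a state $(s,i)$, with $I,\ell,z$ evaluated at $s$, define
\[
\psi(t)=I-(t-s)_+f\qquad\text{and}\qquad\Phi=r\int\psi\,d\lambda+\sum_{v\le i}\int\psi_+\,d\bar\mu_v.
\]
Note that $\int\psi\,d\lambda=I-\ell f$. Call the state \emph{good} if $\Phi\le D$. In a good state,
\begin{equation}
\label{eq:good}
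I\le\ell f+D/r\le(1+\ell)f.
\end{equation}
The next two claims move this property backward in time.

\begin{claim}
\label{claim:flow}
If $(s,i)$ is good, then $(s',i)$ is good for every $s'\in[d_i,s]$.
\end{claim}
\begin{proof}
On $[d_i,d_{i+1}]$, all quantities are absolutely continuous functions of $s$, and $f$ is non-increasing. Write $\bar x_v(s)=\bar\mu_v([0,s])$. The coefficient of $z_v$ in the multilinear function $D$ is $-\Pr[S-Y_v<r]\le-f$. So (\ref{eq:surplus}) gives
\[
\frac{dD}{ds}\le-f\sum_{v>i}x_v\le-f\Big(ry+\sum_{v\le i}\bar x_v\Big).
\]
For fixed $t$, since $I'=-f$,
\[
\frac{d\psi(t)}{ds}=-\mathbf 1[t\le s]\,f-(t-s)_+\frac{df}{ds}\ge-\mathbf 1[t\le s]\,f.
\]
The same lower bound holds for the derivative of $\psi(t)_+$. Integrating over $t$ gives $d\Phi/ds\ge-f(ry+\sum_{v\le i}\bar x_v)$. Hence $\Phi-D$ is non-decreasing in $s$.
\end{proof}

\begin{claim}
\label{claim:jump}
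Let $1\le i<k$. If the state $(d_i,i)$ is good and satisfies (i) or (ii) of Theorem~\ref{thm:bernoulli}, then the state $(d_i,i-1)$ is good.
\end{claim}
\begin{proof}
Undecorated symbols refer to $(d_i,i)$, and the superscript $-$ refers to $(d_i,i-1)$. Let $p=z_i(d_i)\le\min\{z,1\}$ and $a=a_i(d_i)=(1-p)/\rho(p)$. Conditioning on $Y_i$ gives
\[
f^-=f+(1-p)\pi\qquad\text{and}\qquad D^-=D+(1-p)(f+\pi).
\]
Define
\[
A=\int\psi\,d\lambda-\int\psi_+\,d\bar\mu_i.
\]
Since $\psi^-\le\psi$ and $\int\psi^-d\lambda=\int\psi\,d\lambda-\ell(1-p)\pi$, we have $\Phi^-\le\Phi+A-L(1-p)\pi$. It therefore suffices to prove
\begin{equation}
\label{eq:goal}
A\le(1-p)\big(f+(1+L)\pi\big).
\end{equation}

Theorem~\ref{thm:bernoulli} gives $\ell\le1$, so $I\le2f$ by (\ref{eq:good}). Thus $\psi(t)\le I\big(1-(t-d_i)_+/2\big)_+$, and
\[
A\le\int\psi\,d\mu_i\le aI.
\]
Because the state is good,
\[
(r+1)(I-\ell f)-A=r\int\psi\,d\lambda+\int\psi_+\,d\bar\mu_i\le D.
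\]
Together these give $(r+1)A\le a(D+Lf+A)$. Since $a\le 1$, we can rearrange this to
\[
A\le\frac{a}{r+1-a}(D+Lf)=\frac{1-p}{(r+1)\rho(p)-1+p}(D+Lf).
\]
Now (\ref{eq:goal}) follows from Theorem~\ref{thm:bernoulli}.
\end{proof}

\mean*

\begin{proof}
Let $s_1$ be the time with $z(s_1)=1$, so that $s_1+\ell(s_1)=\E[\theta]+1$. Suppose first that $\ell(s_1)\ge1$. Use (\ref{eq:tail}) and split $ds=y\,ds+(1-y)\,ds$ to get
\[
\E[T]\le s_1+\int_{s_1}^\infty\tfrac12\ee^{1-z(s)}\,ds\le s_1+\tfrac12+\tfrac12\ell(s_1)\le\E[\theta]+1.
\]

Now suppose that $\ell(s_1)<1$. Then every state with $z>1$ satisfies (ii). Call a state \emph{terminal} if $D\le r(1-z)+r\ell(1-f)$. Every state that is not terminal satisfies (i) or (ii).

The state $(d_k,k-1)$ is good, because $I(d_k)=0$. Apply Claims~\ref{claim:flow} and~\ref{claim:jump} alternately, stopping at the first terminal state of the form $(d_i,i)$. The process stops, since $(0,0)$ is terminal. At the stopping time $s$ the state is both good and terminal, so (\ref{eq:good}) gives
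\[
\E[T]\le s+I\le\E[\theta]+z-\ell(1-f)+D/r\le\E[\theta]+1.\qedhere
\]
\end{proof}

\section{A Bound on the Uncovered Weight}
\label{section:weight}

We first extend Theorem~\ref{thm:mean} to a window of time. Define the convex increasing function
\[
g(t)=\begin{cases}\ee^t,&t\le0,\\1+t,&t\ge0.\end{cases}
\]

\begin{lemma}
\label{lemma:truncate}
For every fractional edge and all real $c\le d$,
\[
\int_c^d\Pr[T>s]\,ds\le\E\big[g\big(d-c-(d-\theta)_+\big)\big].
\]
\end{lemma}
\begin{proof}
Fix $d$, and let $\Psi(c)=\int_c^d(\Pr[T>s]-\Pr[\theta>s])\,ds$. We claim that
\begin{equation}
\label{eq:restart}
\Psi(c)\le\Pr[T>c]\qquad\text{for all }c\le d.
\end{equation}

Let $c\ge0$. Condition on the set $S_0=\{v:\tau_v\le c\}$, where $|S_0|<k$. We build a new fractional edge with requirement $k'=k-|S_0|$ and with $\theta'=(\min\{\theta,d\}-c)_+$. For $v\notin S_0$, let $\mu'_v$ be the image of the restriction of $\mu_v$ to $[0,d]$ under $t\mapsto(t-c)_+$. Add $k'$ new vertices, each having a single atom of mass $\Pr[\theta>d]$ at $d-c$. These measures satisfy the definition of a fractional edge. Let $T'$ be its cover time.

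For $v\notin S_0$, we have $x_{\mu'_v}(s)\le x_v(c+s)$. Hence $z_{\mu'_v}(s)\le z_v(c+s)-z_v(c)$ and $a_{\mu'_v}(s)\le a_v(c+s)$, so $d_{\mu'_v}\ge d_v-c$. Under the conditioning, the times $\tau_v$ with $v\notin S_0$ remain independent. The conditional probability of $\tau_v\le c+s$ is $1$ if $c+s\ge d_v$. Otherwise it is
\[
\frac{z_v(c+s)-z_v(c)}{1-z_v(c)}\ge z_{\mu'_v}(s).
\]
So $\tau_v-c$ is stochastically at most the tentative time of $\mu_v'$. The new vertices have tentative times at least $d-c$ almost surely. Therefore $\min\{T,d\}-c$ is conditionally stochastically at most $T'$. By Theorem~\ref{thm:mean},
\[
\int_c^d\Pr[T>s]\,ds\le\Pr[T>c]\,\big(1+\E[\theta']\big)\le\Pr[T>c]+\int_c^d\Pr[\theta>s]\,ds.
\]
This proves (\ref{eq:restart}) for $c\ge0$. For $c<0$, we have $\Psi(c)=\Psi(\min\{0,d\})\le1=\Pr[T>c]$.

By (\ref{eq:restart}), $\Psi'(c)+\Psi(c)\le\Pr[\theta>c]$ almost everywhere. Since $\Psi$ is bounded, integrating gives
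\[
\Psi(c)\le\int_{-\infty}^c\ee^{s-c}\Pr[\theta>s]\,ds=\E[\min\{1,\ee^{\theta-c}\}].
\]
Adding $\int_c^d\Pr[\theta>s]\,ds=\E[(\min\{\theta,d\}-c)_+]$ proves the lemma.
\end{proof}

Let $b=3.31444\ldots$ be the root of $b(3-2\ln b)=2$ that exceeds $2$, and let $\xi_0=2\ln b=2.39658\ldots$. For $u\ge0$, define
\[
G(u)=\begin{cases}4\ee^{u/2}-bu-\ee^u/b,&u\le\xi_0,\\2,&u\ge\xi_0,\end{cases}\qquad\text{and}\qquad J(u)=\frac{G(u)}{3.65}.
\]
On $[0,\xi_0]$ we have $G'(u)=-(b-\ee^{u/2})^2/b$. So $J$ is positive, non-increasing, and convex. Direct integration gives, in both ranges of $u$,
\begin{equation}
\label{eq:G}
bu+\frac12\int_{\xi_0}^\infty g(u-\xi)\,\ee^{\xi/2}\,d\xi=4\ee^{u/2}-G(u).
\end{equation}

\begin{claim}
\label{claim:J}
The function $J$ has the following properties.
\begin{enumerate}
\item $J(u)\ge\kappa-\nu u$ for all $u\ge0$ and all $(\kappa,\nu)\in\mathcal L$.
\item If $u\le\ln2$, then $g(u-1)-u\le J(u)/2$.
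\item If $u\ge\ln2$, then $g(u-\xi_0)-(1+u-\xi_0)\le\xi_0J(u)/2$.
\end{enumerate}
\end{claim}
\begin{proof}
For the first item, the convex function $J(u)+\nu u$ is minimized where $\ee^{u/2}=b-\sqrt{3.65\,b\nu}$. For $\nu=0.39,\ 0.2,\ 0.1,\ 0$, the minima exceed $1.006,\ 0.872,\ 0.736,\ 0.547$, respectively.

For the second item, $\ee^{u-1}-u\le1/\ee$, while $J(u)\ge J(\ln2)>0.755>2/\ee$.

In the third item, the left side vanishes for $u\ge\xi_0$. At $u=\ln2$, the left side is below $0.886$ and the right side is above $0.904$. On $[\ln2,\xi_0]$, with $\omega=\ee^{u/2}$, the derivative of the right side minus the left side is
\[
\frac{b-\omega}{b}\Big(1+\frac\omega b-\frac{\xi_0}{7.3}(b-\omega)\Big)\ge0.\qedhere
\]
\end{proof}

\window*

\begin{proof}
Write $c=d-u$ and $J=J(u)$. By Claim~\ref{claim:J}, it suffices to prove the inequality with $J$ in place of $\kappa-\nu u$. We bound the contribution of each edge by the expectation of one fixed function, and then sum using (\ref{eq:clock}).

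Let $Q(\xi)=1.08\,\ee^{-\xi}$ for $\xi\ge\xi_0$, and extend $Q$ linearly to $[0,\xi_0]$ so that $Q(1)=1/2$. The slope of the linear piece is below $-0.28$, and the right derivative at $\xi_0$ is above $-0.1$. So $Q$ is convex and decreasing. Since $(\ee/2)^{\exp(1-\xi_0)}<1.08$ and $P$ is convex, $Q\ge P$ on $[1,\infty)$. Define the convex decreasing function
\[
\Gamma(\xi)=g(u-\xi)+JQ(\xi).
\]
Let $\varphi$ equal $\Gamma$ on $[\xi_0,\infty)$, and extend $\varphi$ linearly to $[0,\xi_0]$ so that $\varphi(1)=u+J$.

If $u\le\ln2$, the second item of Claim~\ref{claim:J} says that $\Gamma(1)\le\varphi(1)$. If $u\ge\ln2$, the third item says that the chord of $\Gamma$ over $[0,\xi_0]$ has value at most $\varphi(1)$ at $\xi=1$. In both cases $\varphi$ is positive, decreasing, and convex, and $\varphi\ge\Gamma$ on $[1,\infty)$. If $u\ge\ln2$, then $\varphi\ge\Gamma$ on all of $[0,\infty)$.

Fix an edge $e$. By (\ref{eq:clock}) and (\ref{eq:config}), the data $k_e$, $\lambda_e$, and $(\mu_{e,v})_{v\in e}$ form a fractional edge. By (\ref{eq:config}) and Fact~\ref{fact:basic}, its cover time $T$ is at least $T_e$ when the same $\alpha_v$ are used. Let $\theta$ have law $\lambda_e$, and put $\xi=(d-\theta)_+$ and $z=\E[\xi]=z(d)$. We show that
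\begin{equation}
\label{eq:peredge}
H_e:=\int_c^d\Pr[T>s]\,ds+J\Pr[T\ge d]\le\E[\varphi(\xi)].
\end{equation}
When $z>1$, letting $s\uparrow d$ in (\ref{eq:tail}) gives $\Pr[T\ge d]\le Q(z)$. There are three cases.
\begin{enumerate}
\item $z\le1$. Then $H_e\le u+J=\varphi(1)\le\varphi(z)\le\E[\varphi(\xi)]$ by Jensen's inequality.

\item $z>1$ and $u\ge\ln2$. By Lemma~\ref{lemma:truncate} and Jensen's inequality,
\[
H_e\le\E[g(u-\xi)]+JQ(z)\le\E[\Gamma(\xi)]\le\E[\varphi(\xi)].
\]

\item $z>1$ and $u<\ln2$. We have $z(s)\ge z-(d-s)$ for $s\le d$. Let $t=z-u>0$, and apply (\ref{eq:tail}). If $t\ge1$, the integral in $H_e$ is at most $\frac\ee2(1-\ee^{-u})\ee^{-t}\le\ee^{-t}$. If $t<1$, it is at most
\[
(1-t)+\frac{z-1}2\le\frac{1+\ln2-t}{2}\le\ee^{-t},
\]
where the middle expression is the tangent to $\ee^{-t}$ at $t=\ln2$. Hence $H_e\le\Gamma(z)\le\varphi(z)\le\E[\varphi(\xi)]$.
\end{enumerate}

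By (\ref{eq:clock}), the measure $\sum_ew_e\lambda_e$ has density $\frac W2\ee^{-\theta/2}$ on $[0,\infty)$. Since $\varphi\ge0$, we may extend this density to the whole line, and (\ref{eq:peredge}) gives
\[
\int_c^dR(s)\,ds+JR(d)\le\sum_ew_eH_e\le W\ee^{-d/2}\Big(\varphi(0)+\frac12\int_0^\infty\varphi(\xi)\,\ee^{\xi/2}\,d\xi\Big).
\]
Let $-m$ be the slope of $\varphi$ on $[0,\xi_0]$. The definition of $b$ says that $b(\xi_0-1)=2(b-1)$. So integration by parts gives
\[
\varphi(0)+\frac12\int_0^{\xi_0}\varphi(\xi)\,\ee^{\xi/2}\,d\xi=b\,\varphi(\xi_0)+2m(b-1)=b\,\varphi(1)=b(u+J).
\]
By (\ref{eq:G}), the expression in parentheses therefore equals
\[
4\ee^{u/2}-G(u)+\Big(b+\frac{1.08}b\Big)J.
\]
This is at most $4\ee^{u/2}$, because $b+1.08/b<3.65$.
\end{proof}

\section{An Inequality for the Sum of Bernoulli Random Variables}
\label{section:bernoulli}

It remains to prove Theorem~\ref{thm:bernoulli}.

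\bern*

\begin{proof}
If $f=0$, then $D=0$, so (ii) holds and the conclusion is trivial. Assume $f>0$. In case (ii), replace $z$ by $1$; we still have $\E[S]\ge rz$. Put
\[
q=1-z,\qquad m=r+1,\qquad K=(D/f-rq)_+.
\]

\begin{claim}
\label{claim:moments}
We have $K\le r\pi/f$ and $1-rq\le K\le\sqrt{rz}$. In case (i), we also have
\begin{equation}
\label{eq:ell}
(1+r\ell)(q+\ell)<1.
\end{equation}
\end{claim}
\begin{proof}
Write $S=\sum_vY_v$. For non-negative and non-increasing $h$, the usual size-biasing identity gives
\[
\E[Sh(S)]=\sum_v\E[Y_v]\,\E[h(S-Y_v+1)]\ge rz\,\E[h(S+1)].
\]
Taking $h(t)=\mathbf 1[t\le r]$ gives $r(f+\pi)-D\ge rzf$, that is,
\begin{equation}
\label{eq:first}
D-rqf\le r\pi.
\end{equation}
This proves $K\le r\pi/f$. The bound $K\ge1-rq$ holds because $D\ge f$.

Taking $h(t)=(r-t)_+$ gives $rD-\E[(r-S)_+^2]\ge rz(D-f)$. By Cauchy--Schwarz, $\E[(r-S)_+^2]\ge D^2/f$. Dividing by $f$ and rearranging, we get $(D/f)(D/f-rq)\le rz$. Hence $K^2\le rz$.

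In case (i), let $F=1-f$. By the hypothesis and (\ref{eq:first}),
\[
\pi>(q+\ell)F\qquad\text{and}\qquad\E[(S-r)_+]=D-r+\E[S]>r\ell F.
\]
In particular, $F\ge\pi>0$. The distribution of $S$ is log-concave, being a convolution of log-concave distributions. So $\pi\Pr[S\ge t]\le F\Pr[S=t]$ for all integers $t\ge r$. Summing over $t\ge r$ gives $\pi\big(F+\E[(S-r)_+]\big)\le F^2$, and (\ref{eq:ell}) follows.
\end{proof}

In case (i), the bound $\ell\le1$ follows from (\ref{eq:ell}). Next, $m\rho(p)-1+p$ is non-increasing in $p$ on $[0,4/5]$ and increasing afterwards. So for $p\le z$ it is at least
\[
M=m\rho(\bar z)-1+\bar z>0,\qquad\text{where }\bar z=\min\{z,4/5\}.
\]
After dividing by $f$ and using $K\le r\pi/f$, it suffices to prove
\begin{equation}
\label{eq:S}
rq+K+L\le M\big(1+(1+L)K/r\big).
\end{equation}
Put $j=(M+q)/m$ and $\Delta=j-q$, so that $M=rj+\Delta$. Then (\ref{eq:S}) is equivalent to
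\begin{equation}
\label{eq:S2}
m(\ell-\Delta)\le K\Big(\frac{M(1+m\ell)}r-1\Big).
\end{equation}

Suppose that $r\ge2$. We claim that $\Delta\ge0$ and
\begin{equation}
\label{eq:C0}
j(1+3\Delta)\ge1.
\end{equation}
For $z\le4/5$, we have $j=\rho(z)$ and $\Delta=z/2-z^2/8$, so $j(1+3\Delta)=1+z-\frac54z^2+\frac3{64}z^4\ge1$. For $z=4/5+t$ with $0\le t\le1/5$, we have $j=0.52-t/m$ and $\Delta=0.32+tr/m$. So $j(1+3\Delta)\ge(0.52-t/3)(1.96+2t)\ge1$.

By (\ref{eq:C0}), $M(1+m\Delta)\ge r$, so (\ref{eq:S2}) holds with $\ell$ replaced by $\Delta$. It also holds with $\ell$ replaced by $0$. Indeed, $j\le\rho(z)\le\max\{1-z/2,\,0.52\}$ gives $j\sqrt z\le2/3$, and hence
\[
K(1-M/r)\le K(1-j)\le3j\Delta\sqrt{rz}\le2\sqrt r\,\Delta\le m\Delta.
\]
Both sides of (\ref{eq:S2}) are affine in $\ell$, so it holds whenever $r\ge2$ and $\ell\le\Delta$.

If $r\ge2$ and $\ell>\Delta$, the coefficient of $K$ in (\ref{eq:S2}) is non-negative, so we may replace $K$ by its lower bound $1-rq$. If $r=1$, then $D=f$, and $K$ equals $1-rq$. With this value of $K$, inequality (\ref{eq:S}) reads
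\begin{equation}
\label{eq:S3}
M\Big(\frac1{1+L}+\frac1r-q\Big)\ge1.
\end{equation}
We verify (\ref{eq:S3}) in the remaining cases.
\begin{enumerate}
\item Case (ii). Here $q=0$ and $L\le m$, so the second factor is at least $2m/(m^2-1)$. Also $M=0.52m-0.2\ge\frac m2-\frac1{2m}$, because $0.02m+\frac1{2m}\ge0.2$ by the AM--GM inequality.

\item Case (i) with $r\ge3$ and $\ell>\Delta$. This cannot occur, since (\ref{eq:C0}) would give $(1+r\ell)(q+\ell)\ge(1+3\Delta)j\ge1$, contrary to (\ref{eq:ell}).

\item Case (i) with $r=2$ and $\ell>\Delta$. For $z\le4/7$, we have $j(1+2\Delta)=1+\frac z2-\frac78z^2+\frac1{32}z^4\ge1$, which again contradicts (\ref{eq:ell}). So $z>4/7$.

Inequality (\ref{eq:ell}) says that $\chi(\ell)<z$, where $\chi(t)=t+2t/(1+2t)$ is increasing and concave. The inequality $\chi(0.6z-0.09)\ge z$ holds at $z=1/2$ and at $z=1$, and hence between them. Thus $\ell\le0.6z-0.09$. Using $1/(1+L)\ge(3-L)/4$ and $L=3\ell$, the left side of (\ref{eq:S3}) is at least
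\[
\Big(2-\frac{\bar z}2-\frac{3\bar z^2}8\Big)(0.3175+0.55z).
\]
This product is log-concave on $[4/7,4/5]$ and increasing on $[4/5,1]$. It exceeds $1.005$ at $z=4/7$ and $1.03$ at $z=4/5$.

\item Case (i) with $r=1$. Solving (\ref{eq:ell}) for $\ell$ gives $1+L\le z-1+\sqrt{z^2+4}\le(1+z/2)^2$. Also $M=1-\bar z^2/4\ge1-z^2/4$. So the left side of (\ref{eq:S3}) is at least
\[
\Big(1-\frac{z^2}4\Big)\Big(z+\frac1{(1+z/2)^2}\Big)=1+\frac{z^2}{2+z}-\frac{z^3}4\ge1.\qedhere
\]
\end{enumerate}
\end{proof}

\end{document}
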